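\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\def\bR{\mathbf{R}}
\def\bS{\mathbf{S}}
\def\bT{\mathbf{T}}
\def\bE{\mathbf{E}}
\def\bF{\mathbf{F}}
\def\bD{\mathbf{D}}
\def\bH{\mathbf{H}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\eps{\epsilon}
\def\d{\partial}
\def\indc{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\def\lA{\langle\!\langle}
\def\rA{\rangle\!\rangle}
\def\mo{\mathfrak{o}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Navier-Stokes limit for general collision kernels]{The Incompressible Navier-Stokes Limit\\ of the Boltzmann Equation\\ for All DiPerna-Lions Collision Kernels}
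\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Navier-Stokes-Fourier system from renormalized solutions of the Boltzmann equation in $\bR^3$ for every nonzero collision kernel in the DiPerna-Lions class. No lower bound, spectral gap or compactness is assumed. The fluctuations converge strongly, and the limiting velocity field is a Leray solution even when the initial local Maxwellians generate sound waves. The proof is uniform with respect to the angular cutoff. It therefore also applies to the solutions of the Boltzmann equation without cutoff, and of the Landau-Coulomb equation, that are obtained as limits of cutoff solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the passage from the kinetic theory of gases to incompressible fluid mechanics, for large data and for all times.

A monatomic gas filling $\bR^3$ is described by its density $F(t,x,v)\ge0$ in phase space. When the Knudsen and Mach numbers both equal $\eps$, this density solves the scaled Boltzmann equation
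\begin{equation}\label{Boltz}
\eps^2\d_tF+\eps v\cdot\nabla_xF=\mathcal B(F,F):=\iint_{\bR^3\times\bS^2}(F'F_1'-FF_1)\,b\,d\sigma dv_1 .
\end{equation}
Here $F_1,F',F_1'$ are the values of $F$ at $v_1,v',v_1'$, and
$$
v=V+\tfrac r2\omega,\quad v_1=V-\tfrac r2\omega,\quad v'=V+\tfrac r2\sigma,\quad v_1'=V-\tfrac r2\sigma,\qquad \omega,\sigma\in\bS^2 .
$$
The collision kernel $b=b(r,\alpha)\ge0$ depends on the relative speed $r$ and on the angle $2\alpha$ between $\omega$ and $\sigma$. Exchanging $v'$ and $v_1'$ if necessary, we take it supported in $\alpha\le\pi/4$.

Let $M$ be the standard Gaussian density. Bardos, Golse and Levermore \cite{BGL} set out to prove that the fluctuations $(F-M)/(\eps M)$ of the renormalized solutions of DiPerna and Lions \cite{DPL} are asymptotically governed by Leray solutions of the Navier-Stokes equations. After several intermediate results, among them \cite{LiMa}, Golse and Saint-Raymond obtained the limit for bounded kernels \cite{GSR1}, and then for hard cutoff potentials in the sense of Grad \cite{GSR2}.

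The widest class of cutoff kernels treated so far is, to our knowledge, that of Levermore and Masmoudi \cite{LM}, who work on the torus and include soft potentials. Besides the DiPerna-Lions hypothesis, they assume a power-law lower bound on the collision frequency, an integrability condition on the loss operator, and compactness of the gain operator. Ars\'enio \cite{Ar} obtained the limit for long-range interactions, starting from the solutions with defect measure of Alexandre and Villani \cite{AV1}. For data generating sound waves, strong convergence is known in bounded domains, where boundary layers damp these waves \cite{JM}, and for smooth solutions in the whole space \cite{GT}. For the Landau equation, the results we know of are perturbative: see \cite{GL,CGT} and the references there.

We improve the main theorem of \cite{GSR2} in three ways.

\begin{enumerate}
\item Nothing is asked of the kernel beyond the integrability and growth condition of \cite{DPL}, and $b\not\equiv0$. For example, $b$ may decay faster than any power of $r$, vanish outside an arbitrary set of positive measure, or have arbitrary integrable singularities. That the viscosity is always finite is part of the result.
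\item The theorem is uniform in the kernel, in a sense that allows for the removal of the angular cutoff and for the grazing limit, including the Coulomb case.
\item The convergence is strong, and the energy inequality holds for the velocity field alone, with the thermal and acoustic energies of the initial data subtracted. The inequality in \cite{GSR2} keeps the acoustic energy on its right-hand side, so that it does not identify the limit as a Leray solution when sound waves are present.
\end{enumerate}

\section{Setting and main results}

\subsection{Collision kernels and global solutions}

Consider the following condition on a function $K(r)\ge0$:
\begin{equation}\label{DL}
\int_R^{R+1}K(r)r^2dr\le\varpi(R)(1+R)^4\quad\hbox{for all }R\ge0,
\end{equation}
where $\varpi$ is finite, nonincreasing, and tends to $0$ at infinity. We call $b$ a \emph{DiPerna-Lions kernel} if $\bar b(r)=\int b\,d\sigma$ satisfies \eqref{DL} for some $\varpi$. This is the radial form of the hypothesis of \cite{DPL}, namely $\bar b\in L^1_{loc}(\bR^3)$ and $\int_{|z-v|\le1}\bar b(|z|)dz=o(|v|^2)$.

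To obtain uniform statements we measure kernels by quantities that give little weight to grazing collisions. Set $a=v'-v$, so that $|a|=r\sin\alpha$, and
$$
s=\min(1,|a|),\qquad \tilde b(r,\alpha)=(\cos\alpha)^{-3}\,b(r/\cos\alpha,\alpha),
$$
$$
\lambda=\int b\sin^2\!\alpha\,d\sigma,\quad m=\int bs^2d\sigma,\quad
K=\Big(1+\frac1r\Big)m+\int_{|a|\le1}|\tilde b-b|\,d\sigma .
$$
Note that $\min(1,r^2)\lambda\le m\le r^2\lambda$.

\begin{Def}
A family of DiPerna-Lions kernels is \emph{admissible} if the associated functions $K$ satisfy \eqref{DL} with a common $\varpi$, and the functions $\lambda$ are bounded below by a common measurable $\lambda_*\ge0$ which is not a.e.\ zero.
\end{Def}

The following families are admissible (Appendix C).

\begin{itemize}
\item[(E1)] Any single DiPerna-Lions kernel that is not a.e.\ zero.
\item[(E2)] The truncations $b_j=b\indc_{\alpha>1/j}$, for $j$ large, of any nonzero kernel $b$ for which $K+\lambda$ satisfies \eqref{DL}. This includes all inverse power laws decaying faster than the Coulomb potential.
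\item[(E3)] The kernels $b_j=r^\gamma\indc_{r>1/j}\,c_j(\alpha)$, where $-3\le\gamma<0$, and $c_j$ is bounded, supported in $\alpha\le1/j$, with $\int c_j\sin^2\!\alpha\,d\sigma=1$. They approximate the Landau operator; $\gamma=-3$ is the Coulomb case.
\end{itemize}

We write $[v]=(1+|v|^2)^{1/2}$, $\la\phi\ra=\int\phi Mdv$, and
$$
d\mu=bMM_1d\sigma dv_1dv,\qquad\lA\Phi\rA=\int\Phi\,d\mu,\qquad\|\Phi\|_\mu^2=\lA|\Phi|^2\rA .
$$
With $G=F/M$ and $h(z)=(1+z)\ln(1+z)-z$, the relative entropy and the entropy production are
$$
H(F|M)=\int\la h(G-1)\ra dx,\qquad
\mathcal E(F)=\tfrac14\int(G'G_1'-GG_1)\ln\frac{G'G_1'}{GG_1}\,d\mu .
$$

\begin{Def}
A \emph{renormalized solution} of \eqref{Boltz} with initial data $F^{in}$ is a nonnegative $F\in C(\bR_+;L^1_{loc}(\bR^3\times\bR^3))$ with $F(0)=F^{in}$, such that
$$
M(\eps^2\d_t+\eps v\cdot\nabla_x)\Gamma(G)=\dot\Gamma(G)\mathcal B(F,F)
$$
for each $\Gamma\in C^1(\bR_+)$ whose derivative $\dot\Gamma$ has bounded support, and
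\begin{equation}\label{entropy}
H(F(t)|M)+\frac1{\eps^2}\int_0^t\!\!\int\mathcal E(F)\,dxdt'\le H(F^{in}|M),\qquad t\ge0 .
\end{equation}
\end{Def}

The solutions constructed in \cite{DPL,Li} and used in \cite{GSR2} have these properties. No conservation law is assumed.

\subsection{The limit theorem}

Let $\cI=\operatorname{span}\{1,v,|v|^2\}$ be the space of collision invariants, and let $\Pi$ be the orthogonal projection on $\cI$ in $L^2(Mdv)$. Set
$$
\delta\phi=\phi'+\phi_1'-\phi-\phi_1,\qquad A=v\otimes v-\tfrac13|v|^2I,\qquad B=\tfrac12(|v|^2-5)v .
$$
As in \cite{GSR2}, the transport coefficients are defined by duality:
\begin{equation}\label{nukappa}
\begin{gathered}
\nu(b)=\tfrac15\sum_{i,j}\cD^*(A_{ij}),\qquad\kappa(b)=\tfrac4{15}\sum_i\cD^*(B_i),\\
\cD^*(\zeta)=\sup_{\phi\in L^\infty}\big(\la\zeta\phi\ra-\tfrac18\|\delta\phi\|_\mu^2\big).
\end{gathered}
\end{equation}

\begin{Thm}\label{main}
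Let $(b_n)$ be an admissible sequence of kernels, and let $\eps_n\to0$. Let $F_n=MG_n=M(1+\eps_ng_n)$ be renormalized solutions of \eqref{Boltz}, with $b=b_n$ and $\eps=\eps_n$, such that
\begin{equation}\label{init}
H(F_n^{in}|M)\le C^{in}\eps_n^2 .
\end{equation}
Then, along a subsequence, $\nu(b_n)\to\nu\in(0,\infty)$, $\kappa(b_n)\to\kappa\in(0,\infty)$, and $g_n(0)$ converges weakly in $L^1_{loc}(dx;L^1([v]^2Mdv))$ to some $g^{in}\in L^2(Mdvdx)$. Write $\Pi g^{in}=\rho_0+u_0\cdot v+\theta_0\frac12(|v|^2-3)$. The subsequence can be chosen so that the following hold.

(a) There is a function $g=u(t,x)\cdot v+\theta(t,x)\frac12(|v|^2-5)$ such that
$$
\begin{aligned}
g_n&\to g&&\hbox{strongly in }L^1_{loc}(dtdx;L^1([v]^2Mdv)),\\
2(\sqrt{G_n}-1)/\eps_n&\to g&&\hbox{strongly in }L^2_{loc}(dtdx;L^2(Mdv)).
\end{aligned}
$$

(b) The pair $(u,\theta)$ is weakly continuous in time with values in $L^2(\bR^3)$, has its gradient in $L^2(\bR_+\times\bR^3)$, and solves
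\begin{equation}\label{NSF}
\begin{gathered}
\d_tu+\Div(u\otimes u)+\nabla p=\nu\Delta u,\qquad\Div u=0,\\
\d_t\theta+\Div(u\theta)=\kappa\Delta\theta,
\end{gathered}
\end{equation}
with $u(0)=\mathbf Pu_0$ and $\theta(0)=\frac35\theta_0-\frac25\rho_0$. Here $\mathbf P$ is the Leray projection.

(c) For all $t\ge0$,
$$
\begin{aligned}
\tfrac12\|u(t)\|_{L^2}^2+\nu\int_0^t\|\nabla u\|_{L^2}^2&\le\tfrac12\|u(0)\|_{L^2}^2+\mathfrak e,\\
\tfrac12\|\theta(t)\|_{L^2}^2+\kappa\int_0^t\|\nabla\theta\|_{L^2}^2&=\tfrac12\|\theta(0)\|_{L^2}^2,
\end{aligned}
$$
where $\mathfrak e=\varliminf\eps_n^{-2}H(F_n^{in}|M)-\frac12\int(\rho_0^2+|u_0|^2+\frac32\theta_0^2)dx$.
\end{Thm}

By (E1), the theorem holds for \emph{every} fixed nonzero DiPerna-Lions kernel.

Suppose that $F_n^{in}$ is the local Maxwellian with density $1+\eps_n\rho_0$, velocity $\eps_nu_0$ and temperature $1+\eps_n\theta_0$, for arbitrary $u_0\in L^2$ and $\rho_0,\theta_0\in L^2\cap L^\infty$. Then $\mathfrak e=0$, so that $u$ is a Leray solution with initial data $\mathbf Pu_0$. In particular it coincides with the strong solution as long as one exists.

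\begin{Cor}\label{cor}
Let $(b_j)$ be as in (E2) or (E3), let $\eps_n\to0$, and let $F_n^{in}$ satisfy \eqref{init}. For each $n$, let $F_n$ be a weak $L^1_{loc}$ limit point, as $j\to\infty$, of renormalized solutions with kernel $b_j$, parameter $\eps_n$ and data $F_n^{in}$. Then, along a subsequence, $g_n\to g$ strongly in $L^1_{loc}(dtdx;L^1([v]^2Mdv))$, where $g$ has the form in (a) and satisfies (b) and (c).

The coefficients are given by \eqref{nukappa}, with $\phi\in C_b^\infty$, and with $\|\delta\phi\|_\mu^2$ computed for the kernel $b$ in case (E2), or replaced by
$$
\tfrac12\iint r^\gamma\,|(v-v_1)\times(\nabla\phi(v)-\nabla\phi(v_1))|^2MM_1dvdv_1
$$
in case (E3).
\end{Cor}

Approximation of the kernel is the procedure used in \cite{AV1,AV2} to obtain global solutions of the Boltzmann equation without cutoff and of the Landau equation. The corollary concerns only solutions obtained as above. It says nothing of other solutions with defect measure, and in this respect it does not contain \cite{Ar}. We also leave open the local energy inequality for $u$, and whether the energy of $g^{in}-\Pi g^{in}$ can be subtracted from $\mathfrak e$.

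\subsection{Tools and notations}

We drop the index $n$, assume $\eps$ small, and set $L=|\ln\eps|$. Constants depend on the kernel only through $\varpi$ and $\lambda_*$. The symbol $\mo$ denotes bounded functions on $\bR_+$ that tend to $0$ at $0$, with the same uniformity. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$, and put $\chi_R=\chi(\cdot/R)$.

The measure $\mu$ and the function $s$ are invariant under the exchange of the two particles, and under the exchange of primed and unprimed velocities. We refer to this as \emph{symmetry}.

Our basic norms carry the \emph{square} of the Gaussian weight:
$$
\|\phi\|_k=\big\|[v]^kM\phi\big\|_{L^2(dv)},\qquad\hbox{so that}\qquad\la[v]^k|\phi|\ra\le C\|\phi\|_{k+2}.
$$
Condition \eqref{DL} gives $\int K(|z|)[z]^{-6}dz\le C$ and $\int_{|z-v|\le1}K(|z|)dz=o(|v|^2)$. Young's convolution inequality and a sum over unit balls then yield
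\begin{gather}
\iint K|\phi\psi_1|MM_1dvdv_1\le C\|\phi\|_6\|\psi\|_6,\label{K1}\\
\int K(|v-v_1|)[v]^kMdv\le\varpi_k(|v_1|)[v_1]^2,\label{K2}
\end{gather}
where $\varpi_k$ is bounded and decreases to $0$. Each of the four velocities $w$ of a collision satisfies $[w]\le[v][v_1]$. Hence, by symmetry, for any two of them $w,w^*$,
\begin{equation}\label{K3}
\lA s^2[w]^k|\phi(w^*)|\rA\le C_k\la[v]^{k+2}|\phi|\ra .
\end{equation}

We measure the fluctuation by
$$
T=\frac{G-1}{G+1}=\tanh\ln\sqrt G,\qquad\bT=\frac{GG_1-1}{GG_1+1},\qquad q=\sqrt{G'G_1'}-\sqrt{GG_1}.
$$
This choice is dictated by the addition formula for $\tanh$:
\begin{equation}\label{tanh}
T+T_1=\bT+\bE,\qquad\bE=\bT\,TT_1 .
\end{equation}
One checks that $|\bT|\le\min(1,2|T|+2|T_1|)$, $|\bT'-\bT|\le2|q|$ and $T^2\le4(\sqrt G-1)^2\le4h(G-1)$.

Define the following functions of $(t,x)$:
$$
Y=\la T^2\ra,\quad D=\|q\|_\mu,\quad\beta=Y+D,\quad E=\la h(G-1)\ra+D+\eps^2 .
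$$
Then $\beta\le4E$. Since $D^2\le\mathcal E(F)$, \eqref{entropy} and \eqref{init} give
\begin{equation}\label{apriori}
\sup_t\int\big(Y+\la h(G-1)\ra\big)dx\le C\eps^2,\qquad\iint D^2dxdt\le C\eps^4 .
\end{equation}
The \emph{exceptional set} at $(t,x)$ is $Z=\{v:|T|>\frac1{10}\}$. Outside $Z$ one has $\frac9{11}\le G\le\frac{11}9$, while $1+G\le Ch(G-1)$ on $Z$. We shall use Young's inequality in the form
\begin{equation}\label{young}
\tfrac1{12}[v]^2G\le h(G-1)+e^{[v]^2/12}.
\end{equation}

Finally, fix an arbitrary $t_*>0$. A sequence $\Psi(t,x)$ that is bounded in $L^\infty(0,t_*;L^2\cap L^\infty)$ is called \emph{dispersing} if $\|\Psi(t)\|_{L^\infty}\to0$ for each $t>0$. It is called a \emph{weight} if it is either dispersing or supported in a fixed compact set. We write $X=o_*(1)$ if $\int_0^{t_*}\!\int|\Psi X|dxdt\to0$ for every weight. This implies convergence in $L^1_{loc}$; dispersing weights are needed only for part (c) of the theorem. The square of a weight is a weight, and $\iint|\Psi|E\le C\eps^2$ by \eqref{apriori}.

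\subsection{Plan of the proof}

The general scheme is that of \cite{GSR2}. We borrow from there the use of $q$, the comparison of the fluctuation with its hydrodynamic projection, and the separate treatment of conservation defects and fluxes.

In Section 3 the spectral gap is replaced by an inequality in the norms $\|\cdot\|_k$ that holds for every kernel. We then estimate the renormalized collision integral at each point $(t,x)$. Concentrations in $x$ are excluded in Section 4, where Serre's compensated integrability \cite{Se} takes the place of velocity averaging in $L^1$. Section 5 shows that the conservation defects vanish. Section 6 identifies the fluxes; as no Fredholm alternative is available, this rests on \eqref{tanh} and a regularization lemma. In Section 7 we use the dispersion of sound waves, an idea familiar from low Mach number limits \cite{DG}, and we follow these waves to infinity in order to subtract their energy.

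\section{Controls in the velocity variable}

In this section $(t,x)$ is fixed and $E<\infty$.

\subsection{Coercivity for every kernel}

Choose a set $\Sigma\subset[r_0,r_1]\subset(0,\infty)$ of positive measure on which $\lambda_*\ge c>0$. Set
$$
\cD_0(\phi)=\iiint_{r\in\Sigma,\ \sigma\in\bS^2}|\delta\phi|^2MM_1d\sigma dv_1dv .
$$
By \eqref{iso} in Appendix A, $\cD_0(\phi)\le C\|\delta\phi\|_\mu^2$.

\begin{Prop}\label{coer}
If $k\ge4$ and $\|\phi\|_k<\infty$, then $\|\phi-\Pi\phi\|_k^2\le C_k\cD_0(\phi)$.
\end{Prop}

\begin{proof}
Put $a_*=v_1'-v=-\frac r2(\sigma+\omega)$, and recall that $a=\frac r2(\sigma-\omega)$. Then
\begin{equation}\label{rect}
\phi(v)=\phi(v+a)+\phi(v+a_*)-\phi(v+a+a_*)-\delta\phi .
\end{equation}

\underline{Step 1.} Average \eqref{rect} over those $(r,\omega,\sigma)$ with $r\in\Sigma$, $\omega\cdot v\ge|v|/2$ and $|\sigma\cdot v|\le|v|/4$. They form a set whose measure is positive and independent of $v$. On this set, each $w\in\{v',v_1',v_1\}$ satisfies $(w-v)\cdot v\le-r_0|v|/8$, so that $M(w)\ge ce^{r_0|v|/8}M(v)$. In particular $[v]^{2k}M^2\le CMM_1$. For fixed $(r,\omega,\sigma)$ the maps $v\mapsto w$ are translations. Minkowski's inequality thus gives
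\begin{equation}\label{tail}
\|\phi\indc_{|v|>R}\|_k\le C\cD_0(\phi)^{1/2}+Ce^{-r_0R/8}\|\phi\|_k .
\end{equation}

\underline{Step 2.} If the proposition fails, there are $\phi_j$ with $\|\phi_j\|_k=1$, $\Pi\phi_j=0$ and $\cD_0(\phi_j)\to0$. Average \eqref{rect} over all of $\Sigma\times\bS^2\times\bS^2$. The laws of $a$, $a_*$ and $a+a_*$ are absolutely continuous. Hence $\phi_j=f*\phi_j+o(1)$ in $L^2_{loc}$, for a fixed compactly supported $f\in L^1$, and $(\phi_j)$ is relatively compact in $L^2_{loc}$. By \eqref{tail}, a subsequence converges for $\|\cdot\|_k$. Its limit satisfies $\|\phi\|_k=1$, $\Pi\phi=0$ and $\cD_0(\phi)=0$.

\underline{Step 3.} We obtain a contradiction by showing that $\phi\in\cI$. Since $\delta$ commutes with translations, we may mollify and assume that $\phi$ is smooth. For some $r>0$, one has $\delta\phi=0$ for all $v$ and all $a\perp a_*$ with $|a|^2+|a_*|^2=r^2$. Letting $a\to0$ gives $\d_e\phi(v+re_*)=\d_e\phi(v)$ for all orthogonal unit vectors $e,e_*$. The circle of radius $r$ generates the plane $e^\perp$ as an additive group, so $\d_{e_*}\d_e\phi=0$. The Hessian of $\phi$ is therefore a scalar matrix at each point, hence constant.
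\end{proof}

Let $\zeta$ be a component of $A$ or $B$. Since $\zeta\perp\cI$, Proposition \ref{coer} gives $|\la\zeta\phi\ra|\le C\|\delta\phi\|_\mu$. So there is a unique $\Theta_\zeta$ in the closure of $\delta(L^\infty)$ in $L^2(\mu)$ such that
\begin{equation}\label{Theta}
\la\zeta\phi\ra=\lA\Theta_\zeta\,\delta\phi\rA\quad\hbox{for all }\phi\in L^\infty,\qquad\cD^*(\zeta)=2\|\Theta_\zeta\|_\mu^2\le C .
\end{equation}
Testing \eqref{nukappa} with a small multiple of $\chi\zeta$ and using \eqref{K3} gives $\cD^*(\zeta)\ge c>0$. Thus $\nu(b)$ and $\kappa(b)$ stay in a compact subset of $(0,\infty)$.

When $\Pi f=\rho+u\cdot v+\theta\frac12(|v|^2-3)$, we set $\Theta[f]=\Theta_A:\nabla_xu+\Theta_B\cdot\nabla_x\theta$. The Gram matrix of the $\Theta_\zeta$ is invariant under $O(3)$, and its traces are fixed by \eqref{nukappa}. Therefore
\begin{equation}\label{gram}
4\|\Theta[f]\|_\mu^2=\tfrac12\nu(b)\big|\nabla u+\nabla u^T-\tfrac23(\Div u)I\big|^2+\tfrac52\kappa(b)|\nabla\theta|^2 .
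\end{equation}

\begin{Prop}\label{relax}
For each $k\ge0$,
\begin{gather}
\|T-\Pi T\|_k+\|T^2\|_k+\la[v]^kT^2\ra+\|T\|_k^2\le C_k\beta,\label{R1}\\
\la[v]^k|T|^3\ra\le\beta\,\mo(\beta).\label{R2}
\end{gather}
\end{Prop}

\begin{proof}
By \eqref{tanh}, $|\delta T|\le2|q|+|TT_1|+|T'T_1'|$. With \eqref{iso}, this gives $\cD_0(T)\le C(D^2+Y^2)$, and Proposition \ref{coer} bounds the first term in \eqref{R1}. Since $|T|\le1$,
$$
T^2\le4(\Pi T)^2+2|T-\Pi T|\le CY[v]^4+2|T-\Pi T| .
$$
This bounds the second term, and the other two follow. Splitting at $|v|=R$, we get $\la[v]^k|T|^3\ra\le C_R\|T^2\|_0\|T\|_0+C\beta/R\le C_R\beta^{3/2}+C\beta/R$. Together with \eqref{R1}, this proves \eqref{R2}.
\end{proof}

\subsection{Collisions with exceptional particles}

A quantity $\cN\ge0$ is called \emph{negligible} if, for each $\eta>0$,
$$
\cN\le\eta E+C_\eta\big(\la\indc_Z\ra+D^2/\eps+\eps^3\big).
$$
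In particular $\cN\le C(E+D^2/\eps)$. The quantities $\la[v]^k\indc_Z\ra$ and $\la G\indc_Z\ra$ are negligible. Indeed, for $R$ large they are at most $C_R\la\indc_Z\ra+C\beta/R$ and $R\la\indc_Z\ra+CE/\ln R$ respectively.

\begin{Lem}\label{LJ}
For each $k$, the following integral is negligible:
$$
J_k=\iint[v]^k\big(m+|T(v)|K\big)(1+G_1)\indc_Z(v_1)MM_1dvdv_1 .
$$
\end{Lem}

\begin{proof}
By \eqref{K2}, the part where $G_1\le4$ is at most $C\la[v]^2\indc_Z\ra$. So we assume $G_1>4$. If $Z_1\subset Z$ satisfies $\la[v]^2G\indc_{Z_1}\ra\le C_1E$, then by \eqref{K2} the contribution of $v_1\in Z_1$ is at most
\begin{equation}\label{Z1}
C_R\la G\indc_Z\ra+2\varpi_k(R)C_1E\quad\hbox{for every }R .
\end{equation}
Fix $\eta$, and let $E_0$ be a small number depending on $\eta$. If $E\ge E_0$, \eqref{young} allows us to take $Z_1=Z$ and $C_1=C/E_0$, and we conclude by taking $R$ large.

Assume now $E<E_0$. Set $R_0^2=3\ln(1/E)$ and
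$$
Z_1=Z\cap\big(\{|v|>R_0\}\cup\{G>E^{-1/4}\}\big).
$$
Then $\la[v]^2G\indc_{Z_1}\ra\le CE$: use \eqref{young} for $|v|>R_0$, and $|v|^2\le12\ln G$ on the rest of $Z_1$. By \eqref{Z1}, we are left with $|v_1|\le R_0$ and $4<G_1\le E^{-1/4}$.

On this set, by \eqref{K1} and \eqref{R1}, the term with $|T|K$ is at most
$$
CE^{-1/4}\|T\|_{k+6}\|\indc_Z\|_6\le CE^{5/4}.
$$
The same bound covers the part of the term with $m$ where $v\in Z$. By \eqref{K2}, the part where $|v_1|\le1$ or $|v|\ge|v_1|/100$ is at most $C\la G\indc_Z\ra$.

In the remaining part, insert an average over those $\sigma\in\bS^2$ with $|\sigma\cdot\omega|\le\frac1{10}$. For these, $|a|,|a_*|\le\frac34r$, hence $|v'|,|v_1'|\le\frac45R_0$. There are two cases.

If $v',v_1'\notin Z$, then $G'G_1'\le(\frac{11}9)^2$, whereas $GG_1\ge\frac9{11}G_1$ with $G_1>4$. Thus $G_1\le Cq^2$. Since $[v]^km\le CR_0^{k+2}\lambda$ and $R_0^2\le6L$, \eqref{iso} bounds this contribution by $CR_0^{k+2}D^2\le CD^2/\eps$.

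Otherwise $v'$ or $v_1'$ lies in $Z\cap\{|v|\le\frac45R_0\}$. This set has Lebesgue measure at most $Ce^{8R_0^2/25}\la\indc_Z\ra\le CE^{1/25}$. For fixed $v_1$ and $r$, the image of $d\omega d\sigma$ under $y=\frac r2(\omega\pm\sigma)$ has density $C/(r^2|y|)$. Here $y$ is $v'-v_1$ or $v_1'-v_1$, and the density is bounded because $r\ge0.99$ and $|y|\ge r/2$. This contribution is therefore at most
$$
CE^{1/25}\la G\indc_Z\ra\int_0^{2R_0}mr^2dr\le CR_0^5E^{26/25}.
$$
Finally $CE^{5/4}+CR_0^5E^{26/25}\le\eta E$ if $E_0$ is small enough.
\end{proof}

\subsection{The renormalized collision integral}

Set $p_0(G)=(3-G)_+$ and $p_1=\min(1,p_0)$. A prime always means evaluation at $v'$. The next lemma adapts the convexity and cancellation arguments of \cite{ADVW,AV1}.

\begin{Lem}\label{LI}
Let $I_j=\lA\indc_{|v|\le2L}[v]^6(p_j'-p_j)^2G_1\rA$ for $j=0,1$. Then $I_0\le C(E+D^2/\eps)$, and $I_1$ is negligible.
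\end{Lem}

\begin{proof}
Write $p=p_j$ and $\psi(G)=\int_1^Gy\,\dot p(y)dy$. Let $f=|T|$ if $j=0$, and $f=\indc_Z$ if $j=1$. Then $|p-p(1)|+|\psi|\le Cf$ and $f\le10|T|$.

Where $|a|\ge1/(4[v])$, one has $1\le16[v]^2s^2$. By \eqref{K3}, this part of $I_j$ is at most $C\la[v]^{10}f^2\ra+CJ_8$. The rest is at most $CI^*$, where
$$
I^*=\lA W(p'-p)^2G_1\rA,\qquad W(v,v')=[\bar v]^6\chi_{3L}(\bar v)\chi(2[\bar v]a),\qquad\bar v=\tfrac12(v+v').
$$
The weight $W$ is symmetric in $(v,v')$, and $I^*<\infty$ since $b$ is a DiPerna-Lions kernel.

As $-\dot p$ is the indicator function of an interval,
$$
G(p'-p)-(\psi'-\psi)=\int_G^{G'}(G-y)\dot p(y)dy\ge\tfrac12(p'-p)^2 .
$$
Multiply by $WG_1$ and integrate. With $P=\min(GG_1,G'G_1')$, one has
\begin{equation}\label{Pq}
G'G_1'-GG_1=q(2\sqrt P+|q|),
\end{equation}
and $P\le3(G_1+G_1')$ where $p'\ne p$. All the integrals thus converge, and by symmetry
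$$
\lA W(p'-p)GG_1\rA=\tfrac12\lA W(p'-p)(GG_1-G'G_1')\rA\le\tfrac14I^*+CL^6D^2 .
$$
Also $\lA W(\psi'-\psi)\rA=0$. Hence
\begin{equation}\label{Istar}
I^*\le CL^6D^2+4\big|\lA W(\psi'-\psi)(G_1-1)\rA\big| .
\end{equation}

In the term with $\psi'$, change variables from $v$ to $v'$ at fixed $v_1$ and $\alpha$. One has $|v'-v_1|=r\cos\alpha$ and $a\perp v'-v_1$, so that $b$ is replaced by $\tilde b$. The last integral in \eqref{Istar} becomes
$$
\iint\psi(w)(G_1-1)M_1\Big(\int(\tilde b\,U_--b\,U_+)d\sigma\Big)dwdv_1,\qquad r=|w-v_1| .
$$
Here $U(v,v')=W(v,v')M(v)$, and $U_\pm$ are the following means:
\begin{itemize}
\item $U_-$ is the mean of $U(w-a,w)$ over the circle $a\perp w-v_1$, $|a|=r\tan\alpha$, which is centered at $0$;
\item $U_+$ is the mean of $U(w,w+a)$ over the circle of jumps of length $r\sin\alpha$, whose center has modulus $r\sin^2\alpha$.
\end{itemize}
Both functions of $a$ are supported in $|a|\le1$, agree at $a=0$, and have $C^2$ norm at most $C[w]^8M(w)$. By Taylor's formula, $|U_--U_+|\le C[w]^8M(w)(1+1/r)s^2$. Writing $\tilde bU_--bU_+=(\tilde b-b)U_-+b(U_--U_+)$, we bound the last term in \eqref{Istar} by
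$$
C\iint K[v]^8f\,|G_1-1|MM_1dvdv_1 .
$$
The part where $v_1\in Z$ is at most $CJ_8$. Elsewhere $|G_1-1|\le C|T_1|$. That part is at most $C\|T\|_{14}^2\le CE$ if $j=0$, by \eqref{K1}, and at most $C\la[v]^{10}\indc_Z\ra$ if $j=1$, by \eqref{K2}.
\end{proof}

Let $\xi(v)$ be smooth, supported in $|v|\le2L$, with $|\xi|+|\nabla\xi|\le C[v]^3$. Let $p=\dot\Gamma$ be Lipschitz on $\bR_+$ and supported in $[0,3]$. The renormalized equation gives
\begin{equation}\label{moment}
\eps^2\d_t\la\xi\Gamma(G)\ra+\eps\Div_x\la v\xi\Gamma(G)\ra=\cC(\xi,p):=\lA\xi p(G)(G'G_1'-GG_1)\rA .
\end{equation}
The last integral converges absolutely, because $G'G_1'\le2GG_1+2q^2$.

\begin{Prop}\label{PC}
Set $\mathcal R=DE^{1/2}+\eps^{-1/2}D^2$.

(a) If $p(1)=0$, then $|\cC(\xi,p)|\le C\mathcal R$.

(b) One has $|\cC(\xi,p_1)+\frac12\lA q\,\delta\xi\rA|\le C\mathcal R$.

(c) If $\xi\in\chi_L\cI$, then $|\cC(\xi,p_1)|\le D\cN^{1/2}$ with $\cN$ negligible.
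\end{Prop}

\begin{proof}
By symmetry and \eqref{Pq},
$$
\cC(\xi,p)=-\tfrac12\lA q\sqrt P\,\delta(\xi p)\rA+O(L^3D^2).
$$
On any symmetric set of collisions, the integral of $P|\delta(\xi p)|^2$ is at most $8$ times that of $\indc_{G\le G'}P|\xi'p'-\xi p|^2$. Suppose $G\le G'$, and write $\xi'p'-\xi p=\xi(p'-p)+(\xi'-\xi)p'$. If $p'\ne p$, then $P\le3G_1$. If $p'\ne0$, then $P\le3\min(G_1,G_1')$. Hence
\begin{equation}\label{split}
P|\xi'p'-\xi p|^2\le C\indc_{|v|\le2L}[v]^6(p'-p)^2G_1+Cs^2p'^2\big([v]^6G_1+[v']^6G_1'\big).
\end{equation}
In the last term we use $G\le2+G\indc_Z$ at $v_1$ and $v_1'$, together with \eqref{K3}.

In case (a), $|p'-p|\le C|p_0'-p_0|$ and $|p|\le C|T|$. Thus
$$
\|\sqrt P\delta(\xi p)\|_\mu^2\le C\big(I_0+J_6+\la[v]^8T^2\ra\big)\le C(E+D^2/\eps).
$$

Now let $p=p_1$, and let $\Omega$ be the set of collisions with at least one velocity in $Z$. By \eqref{split} and \eqref{K3},
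$$
\|\indc_\Omega\sqrt P\delta(\xi p_1)\|_\mu^2+\|\indc_\Omega\delta\xi\|_\mu^2\le C\big(I_1+J_6+\la[v]^8\indc_Z\ra\big),
$$
which is negligible. Outside $\Omega$, one has $\delta(\xi p_1)=\delta\xi$ and $|\sqrt P-1|\le C(|T|+|T_1|+|T'|+|T_1'|)$. So $\|\indc_{\Omega^c}(\sqrt P-1)\delta\xi\|_\mu^2\le CE$, which gives (b). In case (c), $\delta\xi=0$ unless $|v|^2+|v_1|^2>L^2$. Then $\|\indc_{\Omega^c}\sqrt P\delta\xi\|_\mu^2\le C\eps^3$, which gives (c).
\end{proof}

\section{Compactness of the fluctuations}

We use the following case of \cite[Theorem 2.3]{Se}. If $S$ is a bounded, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\bR^4$ whose row-wise divergence is integrable, then
\begin{equation}\label{serre}
\int(\det S)^{1/3}\le C\|\operatorname{Div}S\|_{L^1}^{4/3}.
\end{equation}

In this section $\tau=t/\eps$. For a ball $\mathcal O\subset\bR^3$ and integers $1\le j\le t_*/\eps$, consider the cylinders $Q_j=[j,j+1]\times\mathcal O$ and $Q_j^*=[j-1,j+2]\times2\mathcal O$ in the variables $(\tau,x)$. Let $\psi_j\ge0$ be translates of one cutoff function, supported in the interior of $Q_j^*$ and equal to $1$ near $Q_j$.

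\begin{Prop}\label{UI}
The sequence $\beta/\eps^2$ is uniformly integrable on bounded subsets of $\bR_+\times\bR^3$.
\end{Prop}

\begin{proof}
Since $D/\eps^2$ is bounded in $L^2$, it suffices to consider $\tilde Y=\eps^{-2}Y\indc_{Y>D}$.

Where $Y>D$, the probability density $f=T^2M/Y$ satisfies $\|[v]^2f\|_{L^2}\le C$, by \eqref{R1}. Put $\mathbf v=(1,v)\in\bR^4$. There are then fixed $R,c>0$ such that $f$ gives mass at least $\frac12$ to the set $\{|v|\le R,\ |e\cdot\mathbf v|\ge c\}$, for each unit vector $e\in\bR^4$.

Take $p(G)=(G-1)(3-G)_+$ and $\Gamma(G)=\int_1^Gp$, so that $cT^2\le\Gamma\le CT^2$. The positive semidefinite tensor
$$
S=\eps^{-2}\la\chi_R\,\mathbf v\otimes\mathbf v\,\Gamma(G)\ra
$$
then satisfies $S\ge c\tilde YI$. By \eqref{moment} and Proposition \ref{PC}(a), $|\operatorname{Div}_{\tau,x}S|\le C\eps^{-3}\mathcal R$, which is bounded in $L^1_{loc}(dtdx)$. Thus
$$
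N_j=\int_{Q_j^*}(|S|+|\operatorname{Div}S|)d\tau dx\qquad\hbox{satisfies}\qquad\eps\sum_jN_j\le C .
$$
Applying \eqref{serre} to $\psi_jS$ gives $\int_{Q_j}\tilde Y^{4/3}\le CN_j^{4/3}$. On the other hand, $\int_{Q_j}\tilde Y\le C$ by \eqref{apriori}. Hence, for $\Lambda\ge1$,
$$
\int_{Q_j}\tilde Y\indc_{\tilde Y>\Lambda}\,d\tau dx\le C\min\big(1,\Lambda^{-1/3}N_j^{4/3}\big)\le C\Lambda^{-1/4}N_j .
$$
Sum over $j$, and use \eqref{apriori} for $t\le\eps$:
$$
\int_0^{t_*}\!\!\int_{\mathcal O}\tilde Y\indc_{\tilde Y>\Lambda}\,dxdt\le C(\Lambda^{-1/4}+\eps).
$$
Since $Y\le1$, the left-hand side vanishes unless $\eps\le\Lambda^{-1/2}$.
\end{proof}

\begin{Cor}\label{small}
One has $\eps^{-2}\beta\,\mo(\beta)=o_*(1)$, and $\eps^{-2}\cN=o_*(1)$ for each negligible $\cN$.
\end{Cor}

\begin{proof}
For each $\eta>0$, $\beta\,\mo(\beta)\le\eta\beta+CY\indc_{Y>c_\eta}+C_\eta D^2$. The middle term is handled by Proposition \ref{UI} for compactly supported weights, and by \eqref{apriori} for dispersing ones. The second assertion follows, since $\la\indc_Z\ra\le10^3\la|T|^3\ra\le\beta\,\mo(\beta)$.
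\end{proof}

Define the truncated fluctuation
$$
g^\flat=\frac{\chi_L(v)}\eps\int_1^Gp_1(y)dy .
$$
It lies between $0$ and $(G-1)/\eps$, and $|g^\flat|\le C|T|/\eps$. So it is bounded in $L^2(Mdvdx)$, uniformly in $t$. Since $G-1=2T/(1-T)$,
\begin{equation}\label{gflat}
\eps g^\flat=2T+2T^2+O(|T|^3)+O(|T|\indc_{|v|>L}).
\end{equation}
By \eqref{R1}, for each polynomially bounded $\xi$,
\begin{equation}\label{perp}
|\la\xi(g^\flat-\Pi g^\flat)\ra|\le C\beta/\eps+CY^{1/2},
\end{equation}
which is $O(\eps)$ in $(L^1+L^2)((0,t_*)\times\bR^3)$. Moreover, \eqref{young} and H\"older's inequality give $\la[v]^2(1+G)\indc_Z\ra\le C\la h(G-1)\ra+C\la\indc_Z\ra^{2/3}$. Therefore, uniformly in $t\ge0$,
\begin{equation}\label{ggflat}
\big\la[v]^2\,|(G-1)/\eps-g^\flat|\big\ra=O(\eps^{1/3})\quad\hbox{in }L^1_{loc}(dx).
\end{equation}

\begin{Prop}\label{equi}
Let $U(t,x)\in\bR^5$ be the coordinates of $\Pi g^\flat$ in $\cI$. Then
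$$
\lim_{y\to0}\varlimsup_{\eps\to0}\int_0^{t_*}\!\!\int_{\mathcal O}|U(t,x+y)-U(t,x)|\,dxdt=0 .
$$
\end{Prop}

\begin{proof}
Let $\xi$ run over a basis of the space $\cI+\sum_iv_i\cI$. Using \eqref{moment} with $\chi_L\xi$ and $p_1$, we find the system
$$
\la\xi(\d_\tau+v\cdot\nabla_x)\Pi g^\flat\ra=R_0+\Div_{\tau,x}R_1 .
$$
By Proposition \ref{PC}(b), $R_0$ is bounded in $L^1_{loc}(dtdx)$. The term $R_1$ consists of moments of $g^\flat-\Pi g^\flat$. It tends to $0$ in $L^{5/4}_{loc}(dtdx)$, by \eqref{perp} and the $L^2$ bound.

The left-hand side is a first-order system for $U$ with constant coefficients. Its symbol at $e\in\bR^4\setminus\{0\}$ is injective, because for $f\in\cI$ the polynomial $(e\cdot\mathbf v)f$ belongs to the span of the $\xi$. Apply a left parametrix to the system satisfied by $\psi_jU$. By Mikhlin's theorem and the embedding $L^1(\bR^4)\subset H^{-9/10,5/4}$, we get for small $y$
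$$
\begin{aligned}
\|U(\cdot,\cdot+y)-U\|_{L^1(Q_j)}\le{}&C|y|^{1/10}\big\||R_0|+|R_1|+|U|\big\|_{L^1(Q_j^*)}\\
&+C\|R_1\|_{L^{5/4}(Q_j^*)} .
\end{aligned}
$$
Multiply by $\eps$ and sum over $j$. The times $t\le\eps$ contribute $O(\eps)$.
\end{proof}

\section{Removal of the conservation defects}

For $\xi\in\cI$, and for $\zeta$ a component of $A$ or $B$, define
$$
\bD(\xi)=\eps^{-3}\cC(\chi_L\xi,p_1),\qquad\bF(\zeta)=\eps^{-1}\la\zeta g^\flat\ra .
$$
Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the inner product and the norm of $L^2(Mdvdx)$. Let $\cA=\Pi\,v\cdot\nabla_x$, acting on $\bH=L^2(\bR^3;\cI)$. Consider $f=\varrho+w\cdot v+\vartheta\frac12(|v|^2-3)$, with coefficients that are smooth in $t$ and in the Schwartz class in $x$. Then $(I-\Pi)v\cdot\nabla_xf=A:\nabla w+B\cdot\nabla\vartheta$, so that \eqref{moment} gives
\begin{equation}\label{cons}
\begin{aligned}
\frac d{dt}(g^\flat,f)={}&(g^\flat,\d_tf+\eps^{-1}\cA f)\\
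&+\int\big(\bF(A):\nabla w+\bF(B)\cdot\nabla\vartheta+\bD(f)\big)dx .
\end{aligned}
\end{equation}

\begin{Prop}\label{defect}
For each $\xi\in\cI$, $\bD(\xi)=o_*(1)$.
\end{Prop}

\begin{proof}
By Proposition \ref{PC}(c) and \eqref{apriori}, $\iint|\Psi\bD(\xi)|\le C(\eps^{-2}\iint\Psi^2\cN)^{1/2}$ for each weight $\Psi$. This tends to $0$ by Corollary \ref{small}.
\end{proof}

\section{Identification of the flux terms}

The following lemma is proved in Appendix B. In its statement $G$ is any nonnegative measurable function of $v$, and $\beta$ is any small number.

\begin{Lem}\label{reg}
Assume that $\|T^2\|_k+\|T-\Pi T\|_k\le C_k\beta$ for all $k$. Let $T^\sharp$ be the convolution of $T$ with the centered Gaussian of standard deviation $|\ln\beta|^{-3}$. Then

(a) $\|\delta T^\sharp\|_\mu\le(1+\mo(\beta))\|\bT'-\bT\|_\mu+\beta\,\mo(\beta)$;

(b) $|\la\zeta(T^\sharp-T)\ra|\le\beta\,\mo(\beta)$ whenever $\zeta\perp\cI$ and $|\zeta|+|\nabla\zeta|\le C[v]^3$.

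\noindent The functions $\mo$ depend only on $\varpi$ and on the constants in the hypotheses.
\end{Lem}

From now on $\zeta$ is a component of $A$ or $B$.

\begin{Lem}\label{approx}
For each $\eta>0$ there is $\phi\in C_b^\infty$ such that $\|\delta\phi-\Theta_\zeta\|_\mu\le\eta$. The bounds on $\phi$ and its derivatives depend only on $\eta$, $\varpi$ and $\lambda_*$.
\end{Lem}

\begin{proof}
We may assume $\eta\le1$. Choose $\psi\in L^\infty+\cI$ with $\Pi\psi=0$ and $\|\delta\psi-\Theta_\zeta\|_\mu\le\eta/2$. By Proposition \ref{coer}, $\|\psi\|_k\le C_k$. Apply Lemma \ref{reg} to $G=e^{2\beta\psi}$, for which $T=\tanh(\beta\psi)$ and $|\bT'-\bT|\le\beta|\delta\psi|$. Since $|T/\beta-\psi|\le\min(|\psi|,\beta\psi^2)$, one has $|\la\zeta(T/\beta-\psi)\ra|\le C_R\beta+C/R$ for all $R$. So $\phi=T^\sharp/\beta$ satisfies
$$
\|\delta\phi\|_\mu\le\|\delta\psi\|_\mu+\mo(\beta),\qquad|\la\zeta(\phi-\psi)\ra|\le\mo(\beta).
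$$
By \eqref{Theta},
$$
\|\delta\phi-\Theta_\zeta\|_\mu^2=\|\delta\phi\|_\mu^2-2\la\zeta\phi\ra+\|\Theta_\zeta\|_\mu^2\le\|\delta\psi-\Theta_\zeta\|_\mu^2+\mo(\beta).
$$
It remains to fix $\beta$ small enough, independently of the kernel.
\end{proof}

We return to the solution $G$, with $\beta=Y+D$.

\begin{Lem}\label{closure}
One has $|\la\zeta T\ra-\lA\Theta_\zeta q\rA|\le\beta\,\mo(\beta)$.
\end{Lem}

\begin{proof}
Both terms are $O(\beta)$, so we may assume that $\beta$ is small. Fix $\eta$, take $\phi$ from Lemma \ref{approx}, and set $\Lambda\phi=\int b\,\delta\phi\,d\sigma$. Taylor's formula on the circles of jumps, as in Lemma \ref{LI}, gives $|\Lambda\phi|\le CK\|\phi\|_{C^2}$. Moreover $\Lambda$ commutes with simultaneous translations of $v$ and $v_1$. By \eqref{K2}, the function
$$
\zeta_*=\zeta+4\int\Lambda\phi\,M_1dv_1
$$
therefore satisfies $|\zeta_*|+|\nabla\zeta_*|\le C_\eta[v]^3$. By symmetry, $\zeta_*\perp\cI$ and $\la\zeta_*\psi\ra=\lA(\Theta_\zeta-\delta\phi)\delta\psi\rA$ for bounded $\psi$. Take $\psi=T^\sharp$, and use Lemma \ref{reg} with $\|\bT'-\bT\|_\mu\le2\beta$. For $\beta$ small in terms of $\eta$, we obtain
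$$
|\la\zeta T\ra-\lA\delta\phi\,\delta T\rA|=|\la\zeta_*T\ra|\le4\eta\beta .
$$

Next, $\delta T-q=(\bT'-\bT-q)+(\bE'-\bE)$. The increasing function $f(y)=(y^2-1)/(y^2+1)$ satisfies $|\dot f-1|\le C|f|$ on $\bR_+$. Hence $|\bT'-\bT-q|\le C|q|(|\bT|+|\bT'|)$. Also $\lA\delta\phi(\bE'-\bE)\rA=-2\iint\bE\,\Lambda\phi\,MM_1$. By \eqref{K3}, \eqref{K1} and \eqref{R1},
$$
|\lA\delta\phi(\delta T-q)\rA|\le C_\eta\big(D\la[v]^2T^2\ra^{1/2}+\|T^2\|_6\|T\|_6\big)\le C_\eta\beta^{3/2}.
$$
Finally $|\lA(\delta\phi-\Theta_\zeta)q\rA|\le\eta\beta$.
\end{proof}

\begin{Prop}\label{flux}
Set $\hat q=q/\eps^2$.

(a) One has $\bF(\zeta)=2\eps^{-2}\la\zeta T^2\ra+2\lA\Theta_\zeta\hat q\rA+o_*(1)$. If $\Psi$ is dispersing, then $\eps^{-2}\iint|\Psi\la\zeta T^2\ra|\to0$.

(b) Let $\Psi$ be a sequence of smooth functions, in the Schwartz class in $x$, such that $\Psi$, $\eps\d_t\Psi$ and $\nabla\Psi$ are bounded in $L^\infty(0,t_*;L^2\cap L^\infty)$. Then
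$$
\int_0^{t_*}\!\!\int\Psi\,\lA\Theta_\zeta(\hat q+2\Theta[g^\flat])\rA\,dxdt\to0,
$$
where the derivatives in $\Theta[g^\flat]$ are moved onto $\Psi$.
\end{Prop}

\begin{proof}
The first claim in (a) follows from \eqref{gflat}, \eqref{R2}, Lemma \ref{closure} and Corollary \ref{small}. For the second, \eqref{R1} gives $\la[v]^3T^2\ra\le\eta\beta+C_\eta Y$.

For (b), take $\phi$ from Lemma \ref{approx}, and use \eqref{moment} with $\xi=\chi_L(\phi-\Pi\phi)$ and $p_1$. By Proposition \ref{PC}(b),
$$
\la(\phi-\Pi\phi)(\eps\d_t+v\cdot\nabla_x)g^\flat\ra=-\tfrac12\lA\hat q\,\delta\xi\rA+O(\eps^{-2}\mathcal R).
$$
Integrate against $\Psi$. The last term contributes $O(\eps)$, and $\|\delta\xi-\delta\phi\|_\mu\to0$. By \eqref{perp}, replacing $g^\flat$ by $\Pi g^\flat$ costs $O(\eps)$; the boundary terms in time are $O(\eps)$ as well. The left-hand side then becomes
$$
\la\phi\,(I-\Pi)v\cdot\nabla_x\Pi g^\flat\ra=\lA\delta\phi\,\Theta[g^\flat]\rA .
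$$
Replacing $\delta\phi$ by $\Theta_\zeta$ on both sides costs $C\eta$, with $C$ independent of $\eta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Extract a subsequence along which $\nu(b)$ and $\kappa(b)$ converge, and $g^\flat(0)$ has a weak limit $g^{in}$ in $L^2(Mdvdx)$. By \eqref{ggflat}, $g^{in}$ is also the weak limit of $g_n(0)$.

\subsection{Strong convergence}

The acoustic operator $\cA$ is skew-adjoint on $\bH$. At a frequency $y\ne0$ its symbol has the triple eigenvalue $0$ and the simple eigenvalues $\pm ic|y|$, where $c^2=\frac53$. Its nullspace is
$$
\bH_0=\{u\cdot v+\theta\tfrac12(|v|^2-5):\ \Div u=0\}.
$$
The space $\bH_1=\bH_0^\perp$ is the closure of the functions $\nabla\psi\cdot v+\pi|v|^2$ with $\psi,\pi\in C_c^\infty$. Elements with $C_c^\infty$ coefficients are dense in both spaces.

By \eqref{perp} and Proposition \ref{UI}, the fluxes are locally uniformly integrable. For $\Phi\in\bH_0\cap C_c^\infty$, \eqref{cons} and Proposition \ref{defect} then show that $t\mapsto(g^\flat(t),\Phi)$ is equicontinuous. After a further extraction, there is a bounded, weakly continuous $g:\bR_+\to\bH_0$ such that
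\begin{equation}\label{slow}
(g^\flat(t),\Phi)\to(g(t),\Phi)\quad\hbox{locally uniformly in }t,\hbox{ for all }\Phi\in\bH_0 .
\end{equation}
In particular $g(0)$ is the projection of $g^{in}$ on $\bH_0$, which gives the initial data in (b).

Now let $\Phi\in\bH_1\cap C_c^\infty$ and $N>0$. For $0\le\tau\le N$, the functions $e^{-\tau\cA}\Phi$ are smooth and supported in a fixed ball. By \eqref{cons}, uniformly in such $\tau$,
$$
(g^\flat(t),\Phi)-(g^\flat(t+\eps\tau),e^{-\tau\cA}\Phi)=O(\eps)\quad\hbox{in }L^1(0,t_*).
$$
Passing to polar coordinates in frequency and using Plancherel's theorem in $\tau$, one finds $\int_{\bR}|(f,e^{-\tau\cA}\Phi)|^2d\tau\le C\sup_y\big(|y|^2|\hat\Phi(y)|^2\big)\|f\|^2$. Averaging over $\tau\in[0,N]$, we get
$$
\varlimsup_{\eps\to0}\int_0^{t_*}|(g^\flat(t),\Phi)|\,dt\le C_\Phi N^{-1/2}.
$$
Since $N$ is arbitrary, we conclude with \eqref{slow} that $(g^\flat,\Phi)\to(g,\Phi)$ in $L^1(0,t_*)$ for all $\Phi\in\bH$.

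Thus every mollification in $x$ of $\Pi g^\flat-g$ tends to $0$ in $L^1_{loc}$. By Proposition \ref{equi}, so does $\Pi g^\flat-g$ itself. By \eqref{gflat} and \eqref{R1}, both $g^\flat$ and $2T/\eps$ then converge to $g$ in $L^1_{loc}(dtdx;L^1([v]^kMdv))$, for each $k$. With \eqref{ggflat}, this is the first claim in (a).

For each set $\Omega$ of velocities, \eqref{R1} gives $\la[v]^kT^2\indc_\Omega\ra\le C\beta\|[v]^{-2}\indc_\Omega\|_{L^2(dv)}$. So Proposition \ref{UI} makes $[v]^kT^2/\eps^2$ uniformly integrable for $Mdvdxdt$, locally in $(t,x)$. By Vitali's theorem,
\begin{equation}\label{strong}
2T/\eps\to g\quad\hbox{in }L^2_{loc}(dtdx;L^2([v]^kMdv)).
\end{equation}
The second claim in (a) follows from Corollary \ref{small}, because
$$
|\sqrt G-1-T|^2\le C|T|^3+C(1+G)\indc_Z .
$$

\subsection{The limiting equations}

By \eqref{strong}, in $L^1_{loc}$,
$$
2\eps^{-2}\la AT^2\ra\to\tfrac12\la Ag^2\ra=u\otimes u-\tfrac13|u|^2I,\qquad
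2\eps^{-2}\la BT^2\ra\to\tfrac52u\theta .
$$
By Proposition \ref{flux}(b), \eqref{gram} and \eqref{apriori}, weakly in $L^2(\bR_+\times\bR^3)$,
$$
2\lA\Theta_A\hat q\rA\to-\nu(\nabla u+\nabla u^T),\qquad2\lA\Theta_B\hat q\rA\to-\tfrac52\kappa\nabla\theta .
$$
Since $\Div u=0$, it follows that $\nabla u$ and $\nabla\theta$ belong to $L^2(\bR_+\times\bR^3)$. Take $f\in\bH_0\cap C_c^\infty$ in \eqref{cons}. Propositions \ref{defect} and \ref{flux}(a) then give the weak form of \eqref{NSF}. This proves (b).

\subsection{The energy inequality}

Set $\mathbf a(f_1,f_2)=4\int\lA\Theta[f_1]\Theta[f_2]\rA dx$. By \eqref{gram}, this form depends on the kernel only through $\nu(b)$ and $\kappa(b)$, and we use the same letter for its limit.

\underline{Step 1: the sound wave.} Let $\Phi\in\bH_1$ have its Fourier transform in $C_c^\infty(\bR^3\setminus\{0\})$. Let $f(t)\in\bH$ solve the linearized compressible Navier-Stokes system
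$$
(\d_tf+\eps^{-1}\cA f,\cdot)=-\mathbf a(f,\cdot),\qquad f(0)=\Phi .
$$
Then
\begin{equation}\label{en1}
\tfrac12\|f(t_*)\|^2+\int_0^{t_*}\mathbf a(f,f)\,dt=\tfrac12\|\Phi\|^2 .
\end{equation}
At each frequency $y$ this is a contractive linear differential equation. First-order perturbation of the two simple acoustic eigenvalues gives
$$
\hat f(t,y)=\sum_\pm e^{\pm ic|y|t/\eps-d_0|y|^2t}\hat\Phi_\pm(y)+O(\eps),
$$
uniformly for $t\le t_*$ and $y\in\operatorname{supp}\hat\Phi$. Here $\hat\Phi_\pm$ are the components of $\hat\Phi$ on the two eigenspaces, and $d_0=\frac13(2\nu(b)+\kappa(b))$. By the dispersive estimate for the wave equation, the coefficients of $f$ and all their $x$-derivatives are dispersing. They also satisfy the hypotheses of Proposition \ref{flux}(b).

Use $f$ in \eqref{cons}, and integrate in time. The first term on the right gives $-\int\mathbf a(g^\flat,f)dt$. By Proposition \ref{flux}, the fluxes give the same quantity up to $o(1)$. The defects vanish by Proposition \ref{defect}. Hence
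\begin{equation}\label{en2}
(g^\flat,f)(t_*)+2\int_0^{t_*}\mathbf a(g^\flat,f)\,dt\to(g^{in},\Phi).
\end{equation}

\underline{Step 2: duality.} Let $f_0\in\bH_0\cap C_c^\infty$ and $f_1\in C_c^\infty((0,t_*)\times\bR^3;\cI)$. We use $h(G-1)\ge h(\eps g^\flat)$ and the inequality $h(z)\ge zy-(e^y-1-y)$ with $y=\eps(f_0+f(t_*))$. This gives
$$
\eps^{-2}H(F(t_*)|M)\ge(g^\flat(t_*),f_0+f(t_*))-\tfrac12\|f_0+f(t_*)\|^2-C\eps .
$$
Expanding $\|\hat q+2\Theta[f_1+f]\|_\mu^2\ge0$ and using Proposition \ref{flux}(b), we get
$$
\int_0^{t_*}\!\!\int\|\hat q\|_\mu^2\,dxdt\ge\int_0^{t_*}\big(2\mathbf a(g^\flat,f_1+f)-\mathbf a(f_1+f,f_1+f)\big)dt+o(1).
$$
By \eqref{entropy}, the sum of the two left-hand sides is at most $\eps^{-2}H(F^{in}|M)$. The cross terms $(f_0,f(t_*))$ and $\int\mathbf a(f_1,f)dt$ tend to $0$ by dispersion. With \eqref{slow}, \eqref{en1} and \eqref{en2}, we obtain
$$
\begin{aligned}
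\varliminf\eps^{-2}H(F^{in}|M)\ge{}&(g(t_*),f_0)-\tfrac12\|f_0\|^2+(g^{in},\Phi)-\tfrac12\|\Phi\|^2\\
&+\int_0^{t_*}\big(2\mathbf a(g,f_1)-\mathbf a(f_1,f_1)\big)dt .
\end{aligned}
$$
Take the supremum over $f_0$, $f_1$ and $\Phi$. The supremum over $\Phi$ equals $\frac12\|\Pi g^{in}\|^2-\frac12\|g(0)\|^2$. Therefore
\begin{equation}\label{en3}
\tfrac12\|g(t_*)\|^2+\int_0^{t_*}\big(\nu\|\nabla u\|_{L^2}^2+\tfrac52\kappa\|\nabla\theta\|_{L^2}^2\big)dt\le\tfrac12\|g(0)\|^2+\mathfrak e,
\end{equation}
where $\|g\|^2=\|u\|_{L^2}^2+\frac52\|\theta\|_{L^2}^2$.

\underline{Step 3: the temperature.} One has $\d_t\theta-\kappa\Delta\theta=-u\cdot\nabla\theta\in L^1((0,t_*)\times\bR^3)$. Let $\psi_N(y)=N^2(\sqrt{1+y^2/N^2}-1)$. Since $\dot\psi_N$ is bounded, mollification in $x$ justifies testing this equation with $\dot\psi_N(\theta)$. The convection term vanishes, because $\psi_N(\theta)\in H^1$ for a.e.\ $t$ and $u(t)\in L^2$ is divergence-free. Letting $N\to\infty$ gives the equality in (c). Subtracting $\frac52$ times this equality from \eqref{en3} gives the inequality in (c). As $t_*$ is arbitrary, Theorem \ref{main} is proved. \qed

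\subsection{Proof of Corollary \ref{cor}}

For $\phi\in C_b^\infty$, $\|\delta\phi\|_{\mu_j}^2$ converges to the stated form. This follows from monotone convergence in case (E2), and from Taylor's formula in case (E3). By Lemma \ref{approx}, the suprema in \eqref{nukappa} are attained, up to any prescribed error, by a sequence $\phi_j$ that is bounded in $C_b^\infty$. Along a subsequence $\phi_j\to\phi$ in $C^1_{loc}$. Since the measures $s^2d\mu_j$ are bounded and tight, $\|\delta(\phi_j-\phi)\|_{\mu_j}\to0$. Hence $\nu(b_j)$ and $\kappa(b_j)$ converge to the stated values.

Let $g_{n,j}$ be the fluctuations of the approximating solutions, where $j$ runs along the subsequence defining $F_n$. Let $(\varphi_i)$ be a sequence in $C_c(\bR_+\times\bR^6)$ that separates the points of $L^1_{loc}$. Choose $j_n\ge n$ so that $|\int(g_{n,j}-g_n)\varphi_i|\le1/n$ for all $i\le n$ and $j\ge j_n$. By Theorem \ref{main}, along a subsequence $g_{n,j_n}$ converges to some $g$ satisfying (b) and (c).

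For any other choice $j_n'\ge j_n$, the theorem shows that $(g_{n,j_n'})$ is strongly relatively compact in $L^1_{loc}(dtdx;L^1([v]^2Mdv))$. By the choice of $j_n$, its only limit point is $g$. Thus $g_{n,j}\to g$ strongly, uniformly in $j\ge j_n$. Weak lower semicontinuity of the norms as $j\to\infty$ gives $g_n\to g$ strongly. \qed

\appendix

\section{Dirichlet forms on the sphere}

For fixed $r$ and $f\in L^2(\bS^2)$, let
$$
\cF_r(f)=\iint b(r,\alpha)|f(\sigma)-f(\omega)|^2d\omega d\sigma .
$$
By the Funk-Hecke formula, $\cF_r$ is diagonal in spherical harmonics. Its eigenvalue in degree $j$ is $\lambda_j=2\int b\,(1-P_j(\cos2\alpha))d\sigma$, where $P_j$ is the Legendre polynomial. Laplace's formula
$$
P_j(\cos y)=\frac1\pi\int_0^\pi(\cos y+i\sin y\cos\varphi)^jd\varphi
$$
gives $|P_j(\cos y)|\le1-\frac12\sin^2y$ for $j\ge2$. Also $|\dot P_j|\le\frac12j(j+1)$ on $[-1,1]$, and $\lambda_1=4\lambda$. Since $\alpha\le\pi/4$, it follows that
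\begin{equation}\label{eig}
2\lambda\le\lambda_j\le2j(j+1)\lambda,\qquad j\ge1 .
\end{equation}

One has $MM_1dvdv_1=(2\pi)^{-3}e^{-|V|^2-r^2/4}dV\,r^2drd\omega$. Applying the lower bound in \eqref{eig} for each $(V,r)$, we obtain, for all $\Phi(v,v_1)\in L^2_{loc}$,
\begin{equation}\label{iso}
\iiint_{\sigma\in\bS^2}\lambda(r)|\Phi'-\Phi|^2MM_1d\sigma dv_1dv\le C\|\Phi'-\Phi\|_\mu^2 .
\end{equation}
Reducing to an isotropic kernel is a classical device: see for instance \cite{BM}. We use \eqref{iso} with $\Phi=\phi+\phi_1$ and with $\Phi=\sqrt{GG_1}$.

\section{Proof of the regularization lemma}

Set $\ell=|\ln\beta|$, and write $O(\beta^\infty)$ for quantities smaller than any power of $\beta$. Let $\cG$ be the Gaussian of standard deviation $\ell^{-3}$, and let $\cG_0=\cG\indc_{|y|\le\ell^{-2}}$. Outside the ball $|y|\le\ell^{-2}$, all moments of $\cG$ and $|\nabla\cG|$ are $O(\beta^\infty)$. Translations by $|y|\le\ell^{-2}$ change Gaussian weights by a factor $1+O(1/\ell)$ on balls of radius $O(\ell)$. Since $\cG$ is a $j$-fold convolution of Gaussians and $|T|\le1$, derivatives of order $j\ge1$ in unit directions satisfy
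\begin{equation}\label{deriv}
|\nabla^jT^\sharp|\le(\sqrt j\,\ell^3)^j .
\end{equation}
Put $\psi=T-\Pi T$, so that $|\psi|\le C[v]^2$. Convolution with $\cG$ preserves $\cI$.

\smallskip
\underline{Proof of (b).} One has $\la\zeta(T^\sharp-T)\ra=\int\psi\,((\zeta M)^\sharp-\zeta M)dv$. The region $|v|>\ell$ contributes $O(\beta^\infty)$. Elsewhere $|(\zeta M)^\sharp-\zeta M|\le C\ell^{-2}[v]^4M+O(\beta^\infty)$. The integral is therefore $O(\ell^{-2}\beta)$.

\smallskip
\underline{Proof of (a).} We split $\|\delta T^\sharp\|_\mu^2$ into three regions.

\emph{Region 1: $|V|>\ell$ or $r>\ell$.} Since $|\delta T^\sharp|\le C\ell^3s$, this contributes $O(\beta^\infty)$.

\emph{Region 2: $|V|\le\ell$ and $r\le\ell^{-7}$.} Here
$$
|\delta T^\sharp|=|\delta\psi^\sharp|\le s\int_0^1\big(|\nabla\psi^\sharp(v+ta)|+|\nabla\psi^\sharp(v_1-ta)|\big)dt,
$$
and $MM_1$ is comparable with $M^2$ at each of these points. Moreover
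$$
\|\indc_{|v|\le2\ell}\nabla\psi^\sharp\|_0\le C\ell^3\|\psi\|_0+O(\beta^\infty)\le C\ell^3\beta .
$$
As $m\le rK$, the contribution is at most $C\ell^6\beta^2\int_0^{\ell^{-7}}mr^2dr\le C\beta^2/\ell$.

\emph{Region 3: $|V|\le\ell$ and $\ell^{-7}\le r\le\ell$.} For fixed $(V,r)$, let
$$
f(y)=T^\sharp(V+ry/2)+T^\sharp(V-ry/2),\qquad N=\lceil\ell^9\rceil .
$$
By \eqref{deriv}, $f$ differs from its Taylor polynomial of degree $N$ by a function whose Lipschitz constant on the unit ball is at most
$$
2(\sqrt{N+1}\,\ell^4)^{N+1}/N!=O(\beta^\infty).
$$
That polynomial contains no spherical harmonic of degree greater than $N$. The harmonics of degree greater than $N$ thus contribute $\lambda\,O(\beta^\infty)$ to $\cF_r(f)$.

On the sphere, \eqref{tanh} gives $f=\cG_0*\bT+\cG_0*\bE+O(\beta^\infty)$, the convolutions being in $V$. Project on degrees at most $N$, and use \eqref{eig} for the last two terms:
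$$
\cF_r(f)^{1/2}\le\cF_r(\cG_0*\bT)^{1/2}+CN\lambda^{1/2}\|\cG_0*\bE\|_{L^2(\bS^2)}+\lambda^{1/2}O(\beta^\infty).
$$
Now take the weighted $L^2$ norm in $(V,r)$, and use Minkowski's inequality. The norm of $\delta T^\sharp$ on Region 3 is at most
\begin{equation}\label{reg3}
(1+C/\ell)\|\bT'-\bT\|_\mu+CNX^{1/2}+O(\beta^\infty),
\end{equation}
where, since $|\bE|\le2|TT_1|(|T|+|T_1|)$,
$$
X=\iint_{\ell^{-7}\le r\le\ell}\lambda\,T^2T_1^4MM_1dvdv_1 .
$$

Let $\varsigma_r$ be the uniform probability measure on the sphere of radius $r$. Then $\varsigma_r*\varsigma_r\le C/(r^2|z|)$. The Hardy-Littlewood-Sobolev inequality therefore gives $\|\varsigma_r*\varphi\|_{L^2}\le Cr^{-1}\|\varphi\|_{L^{6/5}}$. Hence
$$
X\le C\|T^2\|_0\|T^4M\|_{L^{6/5}}\int_{\ell^{-7}}^\ell\lambda r\,dr\le C\ell^{26}\beta\,\|T^4M\|_{L^{6/5}} .
$$
Where $M\ge\beta^{1/2}$, one has $(T^4M)^{6/5}\le\beta^{-2/5}T^4M^2$, and this part of the last norm is $O(\beta^{4/3})$. Where $M<\beta^{1/2}$, one has $|v|^2\ge\ell/2$. By H\"older's inequality, that part is at most
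$$
\|T^2\|_{2k+2}\,\big\|[v]^{-2k-2}\indc_{|v|^2\ge\ell/2}\big\|_{L^3}\le C_k\ell^{-k}\beta\quad\hbox{for every }k .
$$
Thus $N^2X\le C\beta^2/\ell$, and (a) follows from \eqref{reg3}. \qed

\section{Admissibility of the examples}

(E1) One has $(1+1/r)m\le2\bar b$. If $r\sin\alpha\le1$, then $0\le r/\cos\alpha-r\le2$. The substitution $r\mapsto r/\cos\alpha$ therefore gives
$$
\int_R^{R+1}\!\!\int_{|a|\le1}\tilde b\,d\sigma\,r^2dr\le\int_R^{R+3}\bar b\,r^2dr .
$$
So $K$ satisfies \eqref{DL}, and we take $\lambda_*=\lambda$.

(E2) The function $K$ of $b_j$ is at most that of $b$. Also $\bar b_j\le Cj^2\lambda$, so that $b_j$ is a DiPerna-Lions kernel. The function $\lambda$ of $b_j$ increases with $j$. For the potential $|x|^{-d}$ with $d>1$, one has $b=r^{1-4/d}c(\alpha)$, where $c(\alpha)$ is of order $\alpha^{-2-2/d}$. Then $K+\lambda\le C(r^{1-4/d}+r^{1-2/d})$, which satisfies \eqref{DL}.

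(E3) Each $b_j$ is bounded, with $m\le r^{\gamma+2}$ and $\lambda\ge r^\gamma\indc_{r>1}$. Moreover
$$
|\tilde b_j-b_j|\le Cr^\gamma c_j(\alpha)\big((\gamma+3)\sin^2\!\alpha+\indc_{\cos\alpha<jr\le1}\big).
$$
The first term contributes $C(\gamma+3)r^\gamma$ to $K$, and is absent in the Coulomb case. The second is supported in $r\le1$, and its integral against $r^2drd\sigma$ is at most $Cj^{-3-\gamma}\le C$.

\end{document}
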